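\documentclass[12pt]{article}
\usepackage[T1]{fontenc}
\usepackage{geometry}
\usepackage{amsmath,amsthm,amssymb}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{cor}{Corollary}
\newtheorem{lem}{Lemma}
\newtheorem{prop}{Proposition}
\theoremstyle{definition}
\newtheorem{defn}{Definition}
\theoremstyle{remark}
\newtheorem{rem}{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\one}{\mathbf{1}}

\begin{document}

\title{An Exponential Recovery Property for the Signature of a Random Path}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that the first $n$ components of the signature of a Brownian motion in $\R^d$, $d\geqslant2$, determine the sample path up to a uniform error which is exponentially small in $n$, and that no method of recovery converges faster than exponentially. This gives a rate in the theorem of Le Jan and Qian, optimal up to the constant in the exponent. The same holds for fractional Brownian motion with any Hurst parameter $H>1/4$. By contrast, no rate better than a power of $n$ holds uniformly over tree-reduced paths of length one. The proof rests on polynomial one forms, found by counting parameters, which isolate a piece of the path of duration $\delta$ and have degree only $O(\log(1/\delta))$.
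\end{abstract}

\section{Introduction and main results}

Hambly and Lyons \cite{HL10} proved in 2010 that a path $X:[0,1]\to\R^d$ of finite length is determined, up to tree-like equivalence, by its \textit{signature}, the sequence of iterated integrals
\[
\int_{0<t_1<\cdots<t_m<1}dX_{t_1}\otimes\cdots\otimes dX_{t_m},\qquad m\geqslant1 .
\]
Le Jan and Qian \cite{LQ13} then showed that the Stratonovich signature of a Brownian motion determines its sample path almost surely. Their theorem was extended to diffusions by Geng and Qian \cite{GQ16}, and to Gaussian processes by Boedihardjo and Geng \cite{BG15}. The uniqueness theorem for all weakly geometric rough paths is due to Boedihardjo, Geng, Lyons and Yang \cite{BGLY16}. See also \cite{STT26} for a recent proof in the finite length case, and \cite{Med26} for the recovery of length.

All of these results use the entire signature. In practice one only has the \textit{truncated signature} $S_n(X)$, made up of the components of degree $m\leqslant n$. This is a list of about $d^n$ numbers, and it is natural to ask how accurately they describe the path. Inversion procedures were developed by Lyons and Xu \cite{LX18}, by Chang, Duffield, Ni and Xu \cite{CDNX17} and by Geng \cite{Geng17}. The rates that we know of, for infinite dimensional classes of paths, are at best negative powers of $n$, and thus only logarithmic in the size of the data.

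In the worst case this cannot be improved. Iterated commutators give non-trivial reduced lattice loops with $O(n^2)$ steps whose first $n$ signature components vanish (cf.\ Malestein and Putman \cite{MP10}). Rescaled to length one, such a loop has diameter at least of order $n^{-2}$, yet $S_n$ does not distinguish it from the constant path.

In this article we show that typical paths are recovered exponentially faster. Throughout, $d\geqslant2$, paths start at the origin, and $\|\cdot\|_\infty$ is the uniform norm on $[0,1]$. The signature of a fractional Brownian motion is that of its canonical rough path lift \cite{CQ02}. For $H=1/2$ it is the Stratonovich signature of Brownian motion.

\begin{thm}\label{thm:main}
Let $X$ be a fractional Brownian motion in $\R^d$ with Hurst parameter $H\in(1/4,1)$. There are constants $c=c(H)>0$ and $C=C(H,d)$ such that the following hold for all large $n$.

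(i) The conditional expectation $\hat X_n\triangleq\E[X\,|\,S_n(X)]$ satisfies
\[
\E\|X-\hat X_n\|_\infty\leqslant d^{-cn}.
\]

(ii) For every Borel map $\Psi$ from truncated signatures to continuous paths,
\[
\PP\left(\|X-\Psi(S_n(X))\|_\infty\leqslant d^{-5n}\right)\leqslant Cn\,d^{-n}.
\]
\end{thm}

Thus the best possible error lies between two negative powers of the number of signature coordinates used. Markov's inequality and the Borel--Cantelli lemma give the following quantitative form of the Le Jan--Qian theorem.

\begin{cor}
Almost surely, $d^{-5n}\leqslant\|X-\hat X_n\|_\infty\leqslant d^{-cn/2}$ for all large $n$.
\end{cor}

If the path is only wanted up to reparametrization, then neither roughness nor knowledge of the law is needed. The \textit{Fr\'echet distance} is
\[
d_F(X,X')\triangleq\inf_{\alpha,\alpha'}\|X\circ\alpha-X'\circ\alpha'\|_\infty ,
\]
where $\alpha,\alpha'$ run over continuous non-decreasing maps of $[0,1]$ onto itself.

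\begin{thm}\label{thm:universal}
There are an absolute constant $c_0>0$ and, for all large $n$, sets $\mathcal R_n$ of weakly geometric rough paths in $\R^d$ with the following properties.

(i) If $X,X'\in\mathcal R_n$ and $S_n(X)=S_n(X')$, then $d_F(X,X')\leqslant d^{-c_0n}$.

(ii) Let $X$ be a fractional Brownian motion with $H\in(1/4,1)$, or let $X_t=\gamma_t+\sigma\int_0^tW_s\,ds$, where $\gamma$ is any Lipschitz path, $\sigma>0$ and $W$ is a Brownian motion in $\R^d$. Then $\PP(X\notin\mathcal R_n)\leqslant d^{-c_0n}$ for all large $n$.
\end{thm}

In particular, an arbitrarily small random $C^1$ perturbation of any Lipschitz path is determined by its truncated signature at an exponential rate. To our knowledge, no exponential rate was previously known for any of these processes.

\begin{rem}
We do not determine the optimal exponent, and our constants $c$ and $c_0$ are very small. The theorems concern the information carried by the exact value of $S_n$. They do not provide a fast or numerically stable algorithm.
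\end{rem}

\section{Proof of the Main Theorems}

The closest precedent for our argument is the use of localized one forms in \cite{LQ13,BGLY16} and in the proof of the non-vanishing theorem of Boedihardjo and Geng \cite{BG19}. There, a piece of the path is isolated by cut-off functions, which are then approximated by polynomials. This gives no useful control on the degree, and the degree is the number of signature components one has to know.

We construct the polynomials directly, using three ingredients. The first is algebraic. There are $d^k$ words of length $k$, so one can find a polynomial of degree $k$ which vanishes to high order at exponentially many points of the path. This is the familiar parameter count behind Siegel's lemma. The second is analytic. Provided that certain numbers are not too small, these polynomials match up the pieces of two paths with the same truncated signature. The third is probabilistic, and shows that for a random path those numbers are indeed not too small.

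\subsection{The algebraic ingredient}

Let $G$ be the group of group-like tensor series over $\R^d$, with unit $\one$. A \textit{polynomial} is a finite linear combination $\phi$ of words $w$ in the letters $y^1,\dots,y^d$, regarded as a linear functional on tensor series. We also identify a word with the corresponding basis tensor. Let $\cP_m$ be the span of the words of length $|w|\leqslant m$, and let $\|\phi\|_1$ be the sum of the absolute values of the coefficients of $\phi$.

A polynomial is determined by its values on $G$. The product $\phi\psi$ is the shuffle product, which is the pointwise product on $G$. Concatenation is written $\phi\otimes\psi$. For $g\in G$, the function $x\mapsto\phi(gx)$ is again a polynomial, in which $w$ has coefficient $\phi(g\otimes w)$. The polynomial $\phi^*(x)\triangleq\phi(x^{-1})$ is obtained by reversing each word $w$ and multiplying it by $(-1)^{|w|}$.

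Every polynomial can be written uniquely as $Q=Q(\one)+\sum_i\partial_iQ\otimes y^i$. We define
\[
\int\phi\,dQ\triangleq\sum_{i=1}^d(\phi\,\partial_iQ)\otimes y^i .
\]
This polynomial vanishes at $\one$ and has degree at most $\deg\phi+\deg Q$. Along the signature path of a smooth path it is the usual indefinite integral.

For a weakly geometric rough path $X$, let $g_t\in G$ be its signature over $[0,t]$, and put $g_{s,t}\triangleq g_s^{-1}g_t$. All parameters are fixed in terms of one large integer $\ell$:
\begin{equation}\label{eq:par}
\delta\triangleq d^{-\ell},\quad k\triangleq1600\ell,\quad D\triangleq205k,\quad
\tau\triangleq\delta^{400}=d^{-k/4},\quad r\triangleq Dk\,\delta^{100}.
\end{equation}
Let $\T\triangleq\{0,\tau,2\tau,\dots,1\}$ and $M\triangleq1/\delta$. The intervals $[i\delta,(i+1)\delta]$ with $0\leqslant i<M$ are called \textit{windows}. Their endpoints lie in $\T$. We always assume that $\ell$ is large enough. In particular $r\leqslant1$, and a factor $k^{Ck}\delta^{-C}$ with $C$ fixed is at most $\delta^{-k}$.

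We call the path \textit{tame} if
\begin{equation}\label{eq:tame}
|w(g_{s,t})|\leqslant\left(k\,|t-s|^{1/4}\right)^{|w|}\quad\text{for all words $w$ and all }0\leqslant s\leqslant t\leqslant1 .
\end{equation}
If $(g_t)$ and $(g'_t)$ are tame, possibly equal, then Chen's identity shows that every $g=g_s^{-1}g'_t$ satisfies
\begin{equation}\label{eq:bounded}
|w(g)|\leqslant(2k)^{|w|}\quad\text{for all words }w .
\end{equation}

We measure polynomials near a point $g\in G$ by
\[
|\phi|_g\triangleq\sum_w\frac{r^{|w|}}{|w|!}\,|\phi(g\otimes w)|,\qquad
|dQ|_g\triangleq\sum_{i=1}^d|\partial_iQ|_g .
\]
Note that $|\phi(g)|\leqslant|\phi|_g$. We say that $\phi$ is \textit{flat} at $g$ if $\phi(g\otimes w)=0$ whenever $|w|<k/2$.

\begin{lem}\label{lem:norms}
(i) We have $|\phi\psi|_g\leqslant|\phi|_g|\psi|_g$. Consequently, $R=\int\phi\,dQ$ satisfies $|dR|_g\leqslant|\phi|_g|dQ|_g$.

(ii) If $(g_t)$ is tame, $Q\in\cP_D$ and $s,t\in\T$, then
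\[
|Q-Q(g_s)|_{g_t}\leqslant\delta^{-401}\max_{t'}|dQ|_{g_{t'}},
\]
where $t'$ runs over the points of $\T$ between $s$ and $t$, endpoints included.

(iii) If $u\in\cP_k$, $\|u\|_1=1$ and $g$ satisfies (\ref{eq:bounded}), then $|u|_g\leqslant(k+1)(2k)^k$. If $u$ is also flat at $g$, then $|u|_g\leqslant\delta^{49k}$.
\end{lem}

\begin{proof}
(i) Translation by $g$ preserves products, so we may take $g=\one$. The shuffle product of two words of lengths $a$ and $b$ is a sum of $(a+b)!/(a!\,b!)$ words of length $a+b$. This gives the first inequality, and the second follows from $\partial_iR=\phi\,\partial_iQ$.

(ii) Since $Q(g\otimes w\otimes y^i)=\partial_iQ(g\otimes w)$ and $r\leqslant1$, we have $|Q-Q(g)|_g\leqslant|dQ|_g$. By (\ref{eq:tame}), the increment $x=g_{t',t'+\tau}$ satisfies $|w(x)|\leqslant(r/D)^{|w|}\leqslant r^{|w|}/|w|!$ for $|w|\leqslant D$. Therefore
\[
|Q(g_{t'+\tau})-Q(g_{t'})|=\Big|\sum_{|w|\geqslant1}Q(g_{t'}\otimes w)\,w(x)\Big|\leqslant|dQ|_{g_{t'}} .
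\]
Now $|Q-Q(g_s)|_{g_t}\leqslant|Q(g_t)-Q(g_s)|+|dQ|_{g_t}$, and the right hand side is bounded by a sum of at most $\tau^{-1}+1\leqslant\delta^{-401}$ terms $|dQ|_{g_{t'}}$.

(iii) A word of length at most $k$ splits into a prefix and a suffix in at most $k+1$ ways. Hence $\sum_w|u(g\otimes w)|\leqslant(k+1)(2k)^k$. In the flat case, every non-zero term of $|u|_g$ has weight at most $r^{k/2}=(Dk)^{k/2}\delta^{50k}$.
\end{proof}

The next lemma produces two polynomials for each window, one to suppress the past and one to suppress the future. It is essential that neither depends on the increments of the path inside the window.

\begin{lem}\label{lem:aux}
Let $J=[s,s']$ be a window. There are polynomials $u,v$, homogeneous of degree $k$ and with $\|u\|_1=\|v\|_1=1$, such that
\[
u\text{ is flat at }g_s^{-1}g_t\ \ (t\in\T,\ t\leqslant s),\qquad
v\text{ is flat at }g_{s'}^{-1}g_t\ \ (t\in\T,\ t\geqslant s').
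\]
They can be chosen as Borel functions of $(g_{t,s})_{t\in\T,\,t\leqslant s}$ and $(g_{s',t})_{t\in\T,\,t\geqslant s'}$ respectively. Moreover, put
\[
\psi_J(x)\triangleq u(g_s^{-1}x)\,v(g_{s'}^{-1}x),\qquad
\Omega_J\triangleq\int\psi_J\,dy^1,\qquad
\lambda_J\triangleq(u\otimes y^1\otimes v^*)(g_{s,s'}).
\]
Then $\Omega_J(g_{s'})-\Omega_J(g_s)=\lambda_J$.
\end{lem}

\begin{proof}
There are $d^k$ unknown coefficients in $u$, and fewer than $(d^{k/4}+1)\,d^{k/2}<d^k$ homogeneous linear conditions. Gaussian elimination gives a non-zero solution depending measurably on the data. The same applies to $v$.

By Chow's theorem, there is a piecewise smooth path $z$ on $[0,1]$ whose signature increments $x_{a,b}$ are such that $x_{0,1}$ agrees with $g_{s,s'}$ up to degree $2k+1$. Since $x_{0,1}^{-1}x_{0,t}=x_{t,1}^{-1}$, we obtain
\[
\Omega_J(g_{s'})-\Omega_J(g_s)=\int_0^1\psi_J(g_sx_{0,t})\,dz^1_t
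=\int_0^1u(x_{0,t})\,v^*(x_{t,1})\,dz^1_t .
\]
By Fubini's theorem, the last integral is $(u\otimes y^1\otimes v^*)(x_{0,1})=\lambda_J$.
\end{proof}

We fix such a Borel choice of $u$ and $v$ once and for all.

\begin{defn}
A weakly geometric rough path is \textit{regular} (at scale $\ell$) if it is tame and $|\lambda_J|\geqslant\delta^{7k}$ for every window $J$.
\end{defn}

\subsection{The analytic ingredient}

This part is deterministic. Its aim is the following result.

\begin{prop}\label{prop:det}
If $X$ and $X'$ are regular and $S_D(X)=S_D(X')$, then $d_F(X,X')\leqslant\delta^{1/50}$.
\end{prop}

The idea is as follows. Along $X$, the polynomial $\Omega_J/\lambda_J$ is very nearly $0$ before the window $J$ and very nearly $1$ after it. We have little control over it inside $J$, or along the other path $X'$. However, differences of consecutive steps for $X'$ form an exact partition of unity. Multiplying the differential of a step for $X$ by a suitable member of this partition gives a one form which is localized on both paths at once. Such forms identify corresponding pieces of the two paths.

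\subsubsection{Polynomial steps}

Let $(g_t)$ be the signature path of a regular $X$. For $J=[i\delta,(i+1)\delta]$, put $q_i\triangleq\Omega_J/\lambda_J$. Then $q_i\in\cP_{2k+1}$ and $q_i(\one)=0$.

\begin{lem}\label{lem:steps}
Let $0\leqslant i<M$ and $t\in\T$.

(i) For every tame path $(g'_t)$, both $|q_i|_{g'_t}$ and $|dq_i|_{g'_t}$ are at most $\delta^{-8k}$.

(ii) If $t\notin(i\delta,(i+1)\delta)$, then $|dq_i|_{g_t}\leqslant\delta^{41k}$.

(iii) If $t\leqslant i\delta$, then $|q_i|_{g_t}\leqslant\delta^{40k}$. If $t\geqslant(i+1)\delta$, then $|q_i-1|_{g_t}\leqslant\delta^{40k}$.
\end{lem}

\begin{proof}
Write $J=[s,s']$. By regularity and Lemma \ref{lem:norms}(i), for every $g\in G$ we have
\[
|dq_i|_g=|\lambda_J|^{-1}|\psi_J|_g\leqslant\delta^{-7k}\,|u|_{g_s^{-1}g}\,|v|_{g_{s'}^{-1}g}.
\]
For $g=g'_t$, Lemma \ref{lem:norms}(iii) bounds this by $\delta^{-7k}(k+1)^2(2k)^{2k}$. Part (i) then follows from Lemma \ref{lem:norms}(ii), since $q_i(g'_0)=0$. For $g=g_t$ with $t\notin(s,s')$, one of $u,v$ is flat at the relevant point, which gives (ii). Part (iii) follows from (ii), Lemma \ref{lem:norms}(ii), and the identities $q_i(g_0)=0$ and $q_i(g_{s'})-q_i(g_s)=1$.
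\end{proof}

Set $q_{-1}\triangleq1$ and $q_M\triangleq0$. For $0\leqslant i\leqslant M$, define
\[
\pi_i\triangleq q_{i-1}-q_i,\qquad U_i\triangleq((i-1)\delta,(i+1)\delta).
\]
Then $\sum_{i=0}^M\pi_i=1$ as polynomials. By Lemma \ref{lem:steps}, for every tame $(g'_t)$,
\begin{equation}\label{eq:pi}
|\pi_i|_{g'_t}\leqslant2\delta^{-8k}\quad(t\in\T),\qquad\quad
|\pi_i|_{g_t}\leqslant2\delta^{40k}\quad(t\in\T\setminus U_i).
\end{equation}

\subsubsection{Matching the two paths}

Let $X,X'$ be as in Proposition \ref{prop:det}. Objects attached to $X'$ carry a prime. For $Q\in\cP_D$, write $Q(S)$ for the common value of $Q(g_1)$ and $Q(g'_1)$.

\begin{defn}
A pair $(i,j)\in\{0,\dots,M\}^2$ is \textit{linked} if there is $Q\in\cP_{4k+2}$ with $Q(\one)=0$ such that:

(a) $|Q(S)|\geqslant\delta^2$;

(b) $|dQ|_{g_t}$ and $|dQ|_{g'_t}$ are at most $\delta^{-17k}$ for all $t\in\T$;

(c) $|dQ|_{g_t}\leqslant\delta^{30k}$ for $t\in\T\setminus U_i$, and $|dQ|_{g'_t}\leqslant\delta^{30k}$ for $t\in\T\setminus U_j$.
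\end{defn}

\begin{lem}\label{lem:links}
(i) Every $i<M$ is the first entry of a linked pair, and every $j<M$ is the second entry of a linked pair.

(ii) If $(i,j)$ is linked, then each coordinate of $X_{i\delta}-X'_{j\delta}$ has absolute value at most $\delta^{1/40}$.

(iii) There are no two linked pairs $(i,j)$ and $(\tilde\imath,\tilde\jmath)$ with $\tilde\imath\geqslant i+2$ and $\tilde\jmath\leqslant j-2$.
\end{lem}

\begin{proof}
(i) Fix $i<M$ and let $Q_j\triangleq\int\pi'_j\,dq_i$ for $0\leqslant j\leqslant M$. By Lemma \ref{lem:norms}(i), Lemma \ref{lem:steps} and (\ref{eq:pi}), each $Q_j$ satisfies (b) and (c) for the pair $(i,j)$. Furthermore, $\sum_jQ_j=q_i$ and $|q_i(S)|\geqslant1/2$. Hence $|Q_j(S)|\geqslant1/(2M+2)\geqslant\delta^2$ for some $j$. The other assertion follows by exchanging the two paths.

(ii) Let $Q$ link $(i,j)$, and let $y$ be a letter. Put $\beta\triangleq y(g_{i\delta})$, $\beta'\triangleq y(g'_{j\delta})$ and $\mu\triangleq100k$. Expanding $((y-\beta)+(\beta'-y))^{2\mu}$ gives
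\begin{equation}\label{eq:binom}
(\beta'-\beta)^{2\mu}\,Q=\sum_{a=0}^{2\mu}\binom{2\mu}{a}R_a,\qquad
R_a\triangleq\int(y-\beta)^a(\beta'-y)^{2\mu-a}\,dQ .
\end{equation}
Each $R_a$ has degree at most $204k+2\leqslant D$, so $R_a(S)$ may be evaluated along either path.

If $a\geqslant\mu$, we use $X$. By tameness, $|y-\beta|_{g_t}$ and $|\beta'-y|_{g_t}$ are at most $2k+r\leqslant3k$ for all $t\in\T$. For $t\in U_i$ we have the better bound $|y-\beta|_{g_t}\leqslant k\delta^{1/4}+r\leqslant3k\delta^{1/4}$. Using (b) inside $U_i$ and (c) outside, we get
\[
|dR_a|_{g_t}\leqslant(3k)^{2\mu}\max\left\{\delta^{\mu/4-17k},\,\delta^{30k}\right\}=(3k)^{2\mu}\delta^{8k}\qquad(t\in\T).
\]
Lemma \ref{lem:norms}(ii) now yields $|R_a(S)|\leqslant(3k)^{2\mu}\delta^{8k-401}$. If $a<\mu$, the same estimate follows by using $X'$ and $U_j$. From (\ref{eq:binom}) and (a) we conclude that
\[
|\beta'-\beta|^{200k}\leqslant(6k)^{2\mu}\delta^{8k-403}\leqslant\delta^{5k}.
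\]

(iii) Suppose that $Q$ and $\tilde Q$ link two such pairs. We evaluate $R\triangleq\int Q\,d\tilde Q$ in two ways. Along $X'$ the form $d\tilde Q$ is concentrated before $dQ$, and along $X$ it is concentrated after $dQ$.

First consider $X'$, and let $t\in\T$. If $t\in U_{\tilde\jmath}$, then $[0,t]$ is disjoint from $U_j$. In that case $|Q|_{g'_t}\leqslant\delta^{30k-401}$ by (c) and Lemma \ref{lem:norms}(ii), while $|d\tilde Q|_{g'_t}\leqslant\delta^{-17k}$. If $t\notin U_{\tilde\jmath}$, then $|Q|_{g'_t}\leqslant\delta^{-17k-401}$ and $|d\tilde Q|_{g'_t}\leqslant\delta^{30k}$. In both cases $|dR|_{g'_t}\leqslant\delta^{13k-401}$. Hence $|R(S)|\leqslant\delta^{13k-802}$.

Next consider $X$, and the polynomial $R-Q(S)\tilde Q=\int(Q-Q(S))\,d\tilde Q$. If $t\in U_{\tilde\imath}$, then $[t,1]$ is disjoint from $U_i$, so $|Q-Q(S)|_{g_t}\leqslant\delta^{30k-401}$. The same two-case estimate gives $|R(S)-Q(S)\tilde Q(S)|\leqslant\delta^{13k-802}$.

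Together with (a), these bounds imply $\delta^4\leqslant2\delta^{13k-802}$, which is false.
\end{proof}

It remains to turn the linked pairs into a pair of reparametrizations. The following elementary fact is proved in the appendix.

\begin{lem}\label{lem:stair}
Let $\mathcal L\subseteq\{0,\dots,M\}^2$ contain $(0,0)$ and $(M,M)$, and project onto both factors. Suppose that it has no two points $(i,j)$, $(\tilde\imath,\tilde\jmath)$ with $\tilde\imath\geqslant i+2$ and $\tilde\jmath\leqslant j-2$. Then there is a lattice path from $(0,0)$ to $(M,M)$, with unit steps rightwards and upwards, all of whose vertices are within $\ell^\infty$-distance $2$ of $\mathcal L$.
\end{lem}

\begin{proof}[Proof of Proposition \ref{prop:det}]
Let $\mathcal L$ consist of the linked pairs together with $(0,0)$ and $(M,M)$. By Lemma \ref{lem:links}, it satisfies the hypotheses of Lemma \ref{lem:stair}. Since $X_0=X'_0$ and $X_1=X'_1$, the estimate in Lemma \ref{lem:links}(ii) holds on all of $\mathcal L$. Let $(\alpha,\alpha')$ parametrize the lattice path scaled by $\delta$. By tameness,
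\[
\|X\circ\alpha-X'\circ\alpha'\|_\infty\leqslant\sqrt d\left(\delta^{1/40}+2k(3\delta)^{1/4}\right)\leqslant\delta^{1/50}.\qedhere
\]
\end{proof}

\subsection{The probabilistic ingredient}

From now on, $X$ is one of the Gaussian processes in Theorem \ref{thm:universal}(ii), and $\cH$ is its Cameron--Martin space. The letter $C$ denotes constants which may depend on $d$ and on the law of $X$.

We use two standard facts. The first is that $g_{s,t}$ is almost surely the limit of the signature increments of the dyadic piecewise linear interpolations of $X$. The second is that there is a random variable $K\geqslant1$ with $\PP(K>x)\leqslant Ce^{-x^2/C}$ such that
\begin{equation}\label{eq:K}
|w(g_{s,t})|\leqslant\left(K|t-s|^{1/4}\right)^{|w|}\quad\text{for all words $w$ and all }0\leqslant s\leqslant t\leqslant1 .
\end{equation}
For fractional Brownian motion, see \cite{CQ02} and \cite[Theorem 15.33]{FV10}, together with Lyons' extension theorem \cite[Theorem 2.2.1]{Lyons98}. For the Lipschitz process both facts are elementary.

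Fix a smooth non-decreasing function $\theta$ which is $0$ on $(-\infty,1/4]$ and $1$ on $[3/4,\infty)$. For an interval $I=[a,a+|I|]\subseteq[0,1]$, put $h_I(t)\triangleq\theta((t-a)/|I|)$. In the fractional case, the spectral representation of $X$ gives, for each coordinate vector $e_i$,
\[
\|h_Ie_i\|_{\cH}^2\leqslant C\int_\R|\widehat{h_I'}(\omega)|^2|\omega|^{2H-1}\,d\omega\leqslant C|I|^{-2H}.
\]
In the Lipschitz case, $\|h_Ie_i\|_\cH=\sigma^{-1}\|h_I''\|_{L^2}$. Thus $\|h_Ie_i\|_\cH\leqslant C|I|^{-3/2}$ in both cases.

Let $E$ be the span of finitely many paths $h_Ie_i$, and let $(f_a)$ be an $\cH$-orthonormal basis of $E$. We can write
\begin{equation}\label{eq:split}
X=Y+h,\qquad h=\sum_a\xi_af_a,
\end{equation}
where $\xi=(\xi_a)$ is a standard Gaussian vector independent of $Y$.

\begin{lem}\label{lem:poly}
Fix $s<t$ and a word $w$. For almost every $Y$, the coordinate $w(g_{s,t})$ agrees almost everywhere with a polynomial in $\xi$ of degree at most $|w|$. Its homogeneous part of degree $|w|$ is the $w$-coordinate of the signature of $h$ over $[s,t]$. If none of the intervals $I$ meets $(s,t)$, then the polynomial is constant.
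\end{lem}

\begin{proof}
By multilinearity, the first two assertions hold for each dyadic interpolation, with $h$ replaced by its interpolation. The third holds for all sufficiently fine interpolations, because $h_I'$ has compact support in the interior of $I$. Polynomials of bounded degree which converge almost everywhere converge coefficientwise. Since the interpolations of $h$ converge to $h$ in $1$-variation, the assertions pass to the limit.
\end{proof}

\subsubsection{Random paths are regular}

We need the following anti-concentration inequality.

\begin{thm}[Carbery and Wright \cite{CW01}, Theorem 8]\label{thm:CW}
There is an absolute constant $C$ with the following property. If $P$ is a non-zero real polynomial of degree at most $p$ in a standard Gaussian vector $\xi$ of any dimension, and $\varepsilon>0$, then
\[
\PP\left(|P(\xi)|\leqslant\varepsilon\|P(\xi)\|_{L^2}\right)\leqslant Cp\,\varepsilon^{1/p}.
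\]
\end{thm}

\begin{prop}\label{prop:reg}
For all large $\ell$, the path $X$ is regular with probability at least $1-\delta^{1/3}$.
\end{prop}

\begin{proof}
Fix a window $J=[s,s']$ and let $p\triangleq2k+1$. Divide $J$ into consecutive intervals $I_1,\dots,I_p$ of equal length. Use the decomposition (\ref{eq:split}) with $E$ spanned by the paths $h_{I_a}e_i$, for $1\leqslant a\leqslant p$ and $1\leqslant i\leqslant d$, and condition on $Y$.

By Lemma \ref{lem:poly}, the polynomials $u,v$ of Lemma \ref{lem:aux} do not depend on $\xi$. Neither does $F\triangleq u\otimes y^1\otimes v^*$. Since $u$ and $v$ are homogeneous, $F$ is homogeneous of degree $p$ with $\|F\|_1=1$. Choose a word $y^{i_1}\otimes\cdots\otimes y^{i_p}$ whose coefficient $\kappa$ in $F$ satisfies $|\kappa|\geqslant d^{-p}$.

Again by Lemma \ref{lem:poly}, $\lambda_J=F(g_{s,s'})$ is a polynomial $P$ of degree at most $p$ on $E$. The path $h=\sum_{a,i}z_{a,i}h_{I_a}e_i$ runs through $p$ straight segments with increments $z_1,\dots,z_p\in\R^d$. Hence the part of $P$ of degree $p$ is $F(e^{z_1}\cdots e^{z_p})$. In it, the monomial $z_{1,i_1}\cdots z_{p,i_p}$ has coefficient $\kappa$. In other words, the constant tensor $\nabla^pP$ satisfies
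\[
\nabla^pP\,(h_{I_1}e_{i_1},\dots,h_{I_p}e_{i_p})=\kappa .
\]
The $p$-th Hermite component of $P$ has $L^2$ norm $\|\nabla^pP\|_{\mathrm{HS}}/\sqrt{p!}$. Therefore
\[
\|P(\xi)\|_{L^2}\geqslant\frac{d^{-p}}{\sqrt{p!}}\left(C(p/\delta)^{3/2}\right)^{-p}\geqslant k^{-Ck}\delta^{3p/2}.
\]
Apply Theorem \ref{thm:CW} with $\varepsilon=\delta^{3p/2}$. Outside an event of probability $Cp\,\delta^{3/2}$, we obtain $|\lambda_J|\geqslant k^{-Ck}\delta^{3p}\geqslant\delta^{7k}$.

There are $1/\delta$ windows, and by (\ref{eq:K}) the path is tame when $K\leqslant k$. So the probability that $X$ is not regular is at most $Cp\,\delta^{1/2}+Ce^{-k^2/C}\leqslant\delta^{1/3}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:universal}]
Given $n$, let $\ell$ be the largest integer for which $D=328000\,\ell\leqslant n$. Let $\mathcal R_n$ be the set of paths which are regular at scale $\ell$. For large $n$ we have $\delta^{1/50}\leqslant d^{-c_0n}$ with $c_0=5\times10^{-8}$. The theorem follows from Propositions \ref{prop:det} and \ref{prop:reg}.
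\end{proof}

\subsubsection{Recovering the parametrization}

For the rest of the paper, $X$ is a fractional Brownian motion. To pass from the Fr\'echet distance to the uniform distance, we need to read off time from the shape of the path, in a way which is stable under small perturbations. We use the truncated variation, whose concentration for fractional Brownian motion was studied by Bednorz and {\L}ochowski \cite{BL15}. We prove the estimate that we need directly. Put $b\triangleq\min\{1,1/H-1\}>0$.

\begin{lem}\label{lem:clock}
Let $X$ and $X'$ be fractional Brownian motions with parameter $H$, defined on one probability space with any joint law. For $0<\varepsilon\leqslant1/9$,
\[
\E\|X-X'\|_\infty\leqslant C\left(\varepsilon^{b/16}+\PP\left(d_F(X,X')\geqslant\varepsilon\right)^{1/2}\right).
\]
\end{lem}

\begin{proof}
For $0<\eta\leqslant1$, define
\[
V_\eta(s,t)\triangleq\sup\sum_{[a,a']}\left(|X^1_{a'}-X^1_a|-\eta\right),
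\]
where the supremum is over finite, possibly empty, families of non-overlapping intervals $[a,a']\subseteq[s,t]$. By (\ref{eq:K}), a family in $[0,1]$ has at most $(K/\eta)^4$ positive terms. In particular, $V_\eta(0,1)$ has all moments.

We first compute the mean, letting $X$ be defined for all positive times. For $s\leqslant t\leqslant t'$, splitting an interval at $t$ shows that
\[
0\leqslant V_\eta(s,t')-V_\eta(s,t)-V_\eta(t,t')\leqslant\eta .
\]
By stationarity of increments, $\varphi(T)\triangleq\E V_1(0,T)$ is superadditive and $\varphi+1$ is subadditive. Fekete's lemma gives $m\in(0,\infty)$ such that $mT-1\leqslant\varphi(T)\leqslant mT$. By self-similarity,
\begin{equation}\label{eq:mean}
\left|\E V_\eta(0,t)-mt\,\eta^{1-1/H}\right|\leqslant\eta .
\end{equation}

Next we bound the variance. Consider a signed sum of the increments of $X^1$ over $\nu$ fixed non-overlapping intervals $I_a\subseteq[0,1]$. If $H\geqslant1/2$, increments are non-negatively correlated, so the sum has variance at most $1$. If $H<1/2$, increments over non-overlapping intervals are negatively correlated, while each is non-negatively correlated with $X^1_1$. The absolute values in the $a$-th row of the covariance matrix therefore add up to at most $2|I_a|^{2H}$. The variance is then at most $2\sum_a|I_a|^{2H}\leqslant2\nu^{1-2H}$.

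If the endpoints are restricted to a finite set, then $V_\eta(0,t)$ is a maximum of finitely many affine functions of a Gaussian vector. The maximum is attained by a family with $\nu\leqslant(K/\eta)^4$. Applying the Gaussian Poincar\'e inequality, and letting the finite set increase to a dense one, we obtain
\begin{equation}\label{eq:var}
\mathrm{Var}\,V_\eta(0,t)\leqslant C\eta^{-4\max\{1-2H,\,0\}}\qquad(t\leqslant1).
\end{equation}

Now put $T_\eta(t)\triangleq m^{-1}\eta^{1/H-1}V_\eta(0,t)$. Since $1/H+4H-3\geqslant1$, the estimates (\ref{eq:mean}) and (\ref{eq:var}) give $\|T_\eta(t)-t\|_{L^2}\leqslant C\eta^b$. The function $T_\eta$ is non-decreasing. Chebyshev's inequality on a grid with mesh of order $\eta^{b/2}$ therefore shows that
\begin{equation}\label{eq:clock}
\sup_{t\leqslant1}|T_\eta(t)-t|\leqslant C\eta^{b/2}
\end{equation}
outside an event of probability $C\eta^{b/2}$.

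Take $\eta=\sqrt\varepsilon$. Consider the event on which $d_F(X,X')<\varepsilon$ and (\ref{eq:clock}) holds for both processes at both levels $\eta$ and $\eta+2\varepsilon$. On this event, choose $\alpha,\alpha'$ with $\|X\circ\alpha-X'\circ\alpha'\|_\infty<\varepsilon$. Let $s=\alpha(x)$ and $t=\alpha'(x)$ for some $x\in[0,1]$. Transferring a family of intervals from $X$ to $X'$ changes each increment by at most $2\varepsilon$. Hence $V_{\eta+2\varepsilon}(0,s)\leqslant V'_\eta(0,t)$, that is,
\[
T_{\eta+2\varepsilon}(s)\leqslant(1+2\eta)^{1/H-1}\,T'_\eta(t).
\]
By (\ref{eq:clock}) and symmetry, $|s-t|\leqslant C\varepsilon^{b/4}$. It follows that
\[
|X_s-X'_s|\leqslant\varepsilon+|X'_t-X'_s|\leqslant CK'\varepsilon^{b/16},
\]
and here $s\in[0,1]$ is arbitrary. The complementary event has probability at most $\PP(d_F(X,X')\geqslant\varepsilon)+C\varepsilon^{b/4}$. On it we use the Cauchy--Schwarz inequality.
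\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}(i)]
Let $X'$ be a copy of $X$ which, given $S_n(X)$, is conditionally independent of $X$ and has the same conditional law. Then $S_n(X')=S_n(X)$ almost surely, and $\hat X_n=\E[X'\,|\,X]$. By Theorem \ref{thm:universal},
\[
\PP\left(d_F(X,X')>d^{-c_0n}\right)\leqslant2d^{-c_0n}.
\]
Jensen's inequality and Lemma \ref{lem:clock}, with $\varepsilon=2d^{-c_0n}$, give
\[
\E\|X-\hat X_n\|_\infty\leqslant\E\|X-X'\|_\infty\leqslant Cd^{-bc_0n/16}.
\]
The claim follows with $c=bc_0/20$.
\end{proof}

\subsubsection{The lower bound}

One cannot argue here by counting dimensions alone, since a single real number can encode a whole path measurably. We use the fact that the signature depends polynomially on the path. The proof of the next lemma is an integration by parts along the fibres, in the spirit of the Cram\'er--Rao inequality.

\begin{lem}\label{lem:lower}
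Let $\xi$ be a standard Gaussian vector in $\R^{2N}$. Let $P:\R^{2N}\to\R^N$ be a polynomial map of degree at most $n$, where $n\geqslant1$, and let $\Phi:\R^N\to\R^{2N}$ be Borel. Then for every $\varepsilon>0$,
\[
\PP\left(|\xi-\Phi(P(\xi))|<\varepsilon\right)\leqslant72\,nN^2\varepsilon .
\]
\end{lem}

\begin{proof}
By approximating $\Phi$ almost everywhere for the law of $P(\xi)$ and using Fatou's lemma, we may assume that $\Phi$ is smooth with compact support.

Choose a maximal set of rows of the Jacobian matrix of $P$ which are generically independent, and let $A$ be the matrix that they form. Off the null set where $\det AA^{\mathsf T}=0$, the matrix
\[
\Pi\triangleq I-A^{\mathsf T}(AA^{\mathsf T})^{-1}A
\]
is the orthogonal projection onto the kernel of the Jacobian. (If $P$ is constant, take $\Pi=I$.) Thus $\mathrm{tr}\,\Pi\geqslant N$ and $\Pi_{ii}\geqslant0$.

Each $\Pi_{ij}$ is bounded by $1$, and is a ratio of polynomials of degree at most $2nN$. On almost every line parallel to a coordinate axis, it therefore extends to a smooth function with at most $4nN$ intervals of monotonicity. Hence $\E|\partial_j\Pi_{ij}|\leqslant8nN$.

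Let $\chi$ be a smooth non-decreasing function with bounded derivative, such that $|\chi|\leqslant2\varepsilon$ and $\chi'=1$ on $[-\varepsilon,\varepsilon]$. Put $\Delta_i\triangleq\xi_i-\Phi_i(P(\xi))$. Since $\Pi$ annihilates the gradient of every component of $P$, we have
\[
\sum_j\Pi_{ij}\,\partial_j\left(\chi(\Delta_i)\right)=\chi'(\Delta_i)\,\Pi_{ii}.
\]
Gaussian integration by parts along the coordinate lines gives
\[
\E\left[\chi'(\Delta_i)\Pi_{ii}\right]=\sum_j\E\left[\chi(\Delta_i)\left(\xi_j\Pi_{ij}-\partial_j\Pi_{ij}\right)\right]\leqslant2N\cdot2\varepsilon\cdot9nN .
\]
Finally, $\sum_i\chi'(\Delta_i)\Pi_{ii}$ is non-negative, and it is at least $N$ on the event in question. Summing the last inequality over the $2N$ values of $i$ proves the lemma.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}(ii)]
Let $N\leqslant2d^n$ be the number of coordinates of $S_n$. Divide $[0,1]$ into $2N$ equal intervals $I_a$. Use (\ref{eq:split}) with $E$ spanned by the paths $h_{I_a}e_1$, each of which has $\cH$-norm at most $CN$. Condition on $Y$. By Lemma \ref{lem:poly}, $S_n(X)=P(\xi)$ for a polynomial map $P:\R^{2N}\to\R^N$ of degree at most $n$.

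We have $X-Y=\sum_az_ah_{I_a}e_1$, where $z_a$ is the increment over $I_a$ of the first coordinate of $X-Y$. Let $\hat z_a$ be the corresponding increment of $\Psi(S_n(X))-Y$. Let $\hat\xi$ be the coordinate vector of $\sum_a\hat z_ah_{I_a}e_1$ in the basis $(f_a)$. Given $Y$, this is a Borel function of $P(\xi)$.

If $\|X-\Psi(S_n(X))\|_\infty\leqslant d^{-5n}$, then $|z_a-\hat z_a|\leqslant2d^{-5n}$ for every $a$. Hence
\[
|\xi-\hat\xi|=\Big\|\sum_a(z_a-\hat z_a)h_{I_a}e_1\Big\|_\cH<CN^2d^{-5n}.
\]
By Lemma \ref{lem:lower}, this has probability at most $CnN^4d^{-5n}\leqslant Cn\,d^{-n}$.
\end{proof}

\begin{rem}
Brownian motion sampled at $d^n$ equally spaced times is determined up to an error of about $d^{-n/2}$. It would be interesting to know whether the truncated signature, which has a comparable number of coordinates, achieves the same exponent.
\end{rem}

\section*{Appendix}

\begin{proof}[Proof of Lemma \ref{lem:stair}]
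Put $\rho(-1)\triangleq0$, and for $0\leqslant i\leqslant M$ let
\[
\rho(i)\triangleq\max\{j:(i_0,j)\in\mathcal L\text{ for some }i_0\leqslant i\}.
\]
Then $\rho$ is non-decreasing and $\rho(M)=M$. The points $(i,j)$ with $\rho(i-1)\leqslant j\leqslant\rho(i)$ are the vertices of a lattice path from $(0,0)$ to $(M,M)$ with steps rightwards and upwards.

We first show that $(i,\rho(i))$ is within distance $1$ of $\mathcal L$. Choose $i_0\leqslant i$ with $(i_0,\rho(i))\in\mathcal L$. If $i_0\geqslant i-1$, there is nothing to prove. Otherwise, choose $j_1$ with $(i,j_1)\in\mathcal L$. The hypothesis on $\mathcal L$ forces $\rho(i)-1\leqslant j_1\leqslant\rho(i)$.

It follows that the vertices $(i,j)$ with $j\geqslant\rho(i)-1$ or $j=\rho(i-1)$ are within distance $2$ of $\mathcal L$. In the remaining case, $\rho(i-1)<j\leqslant\rho(i)-2$, and so $(i,\rho(i))\in\mathcal L$. Choose $i_1$ with $(i_1,j)\in\mathcal L$. Since $j>\rho(i-1)$, we have $i_1\geqslant i$. The hypothesis, applied to $(i,\rho(i))$ and $(i_1,j)$, gives $i_1\leqslant i+1$. Thus $(i,j)$ is within distance $1$ of $\mathcal L$.
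\end{proof}

\end{document}
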